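\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\pol}{\mathrm{pol}}

\begin{document}
\title[Smale's 9th problem with round-off]{Smale's 9th problem with round-off\\ ---\\ On strongly polynomial and backward stable linear programming}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Smale's 9th problem \cite{Smale} asks whether a system of linear inequalities with real coefficients can be solved with a number of arithmetic operations that is polynomial in its dimensions. Smale posed it in exact arithmetic. He added that this model gives only a partial picture, and that one should also allow errors in the input and in the operations.

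Bastounis, Hansen and Vla\v{c}i\'c \cite{BHV} took up the first kind of error. They showed that, with inexact input, no algorithm can always return $K$ correct digits of a minimiser of a linear program (LP). The problem in exact arithmetic has since been solved affirmatively by OpenAI \cite{OpenAI}, and the operation count has been reduced by Li, Tang and Fang \cite{LTF}. These results leave open whether a strongly polynomial algorithm can be numerically stable. We show that it can.

\vspace{2mm}
{\bf Main results (Smale's 9th problem with round-off).} Summary of Theorems \ref{thm:I} and \ref{thm:II}: {\it Suppose that each of the $n$ input entries, and the result of each arithmetic operation, carries an arbitrary relative error of size at most $u$. There are algorithms with runtime polynomial in $n$, independently of the data and of $u$, that achieve the following.
\begin{itemize}
\item[(i)] For $u\le n^{-C}$, any system of linear equations and inequalities is either solved with componentwise backward error $n^Cu$ or declared infeasible. The algorithm is deterministic.
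\item[(ii)] The verdict `infeasible' in (i) is always true of the exact input, although the algorithm never sees that input.
\item[(iii)] For $u\le2^{-\pol(n)}$, a randomised algorithm solves exactly an LP whose entries have relative distance at most $2^{\pol(n)}u$ from those of the input. In particular it returns a minimiser of that LP if there is one.
\end{itemize}
Nothing is assumed about rank, degeneracy, scaling or condition numbers.}
\vspace{2mm}

{\bf\emph{Stability without condition numbers:}} Linear programming in finite precision was analysed by Vera \cite{Vera} and by Cucker and Pe\~na \cite{CP}; see also \cite{CS}. In those results both the precision and the runtime depend on a condition number. Even for square linear systems, the classical componentwise results of Skeel \cite{Skeel1,Skeel2} need either a scaling that depends on the unknown solution, or hypotheses on conditioning. In (i), a backward error of $10^{-K}$ needs $K+O(\log n)$ working digits on every input, and the operation count does not depend on $K$.

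{\bf\emph{Non-computability is compatible with stability:}} The barriers of \cite{BHV} concern the forward error, and they remain in force. By (iii) they do not prevent backward stability. Corollary \ref{cor} turns this into a positive answer to the extended Smale's 9th problem for LP wherever the significant digits of the input determine those of the minimiser.

{\bf\emph{Techniques and earlier work:}} We use the price search of \cite{OpenAI} as a black box (Theorem \ref{thm:prices}). From the same work, as described in \cite{LTF}, we take the idea of compressing the magnitudes of minors in the manner of Frank and Tardos \cite{FT}, restarting at each new magnitude, and bounding the restarts by counting polynomials. Under round-off this is not enough, because a computed minor may consist entirely of error and then has an arbitrary magnitude. The two new steps are as follows. Proposition \ref{prop:engine} performs the compression and a fixed point computation with only $O(\log n)$ guard digits. Lemma \ref{lem:measure} shows that a computed number is either accurate enough to be counted, or harmless in every scaling still under consideration.

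\subsection{The computational problems}
Let $A\in\R^{m\times N}$, $y\in\R^m$, $c\in\R^N$ and $J\subset\{1,\dots,N\}$, and put $n=(m+1)(N+1)$. We consider
\begin{align}
&\text{find }x\text{ with } Ax=y,\ x_J\ge0,\label{eq:F}\\
&\text{find }x\text{ with } Ax\ge y,\label{eq:S}\\
&\text{find }z\in\operatorname*{arg\,min}_x\ \langle c,x\rangle\text{ subject to }Ax=y,\ x\ge0.\label{eq:LP}
\end{align}
Problem \eqref{eq:S} is Smale's. Absolute values and inequalities are entrywise, and $\|\cdot\|$ is the maximum norm.

\section{The round-off model and Smale's 9th problem}

We use the standard model of floating-point arithmetic \cite{Higham}, without overflow or underflow.

\begin{definition}[Machine with round-off]
The machine has real registers, which initially hold $0$, $1$, the unit round-off $u>0$, and the input entries, each of the latter with relative error at most $u$. Each operation $+,-,\times,/$ returns the exact result times $1+\delta$, where $|\delta|\le u$ is chosen by an adversary. Copying, changing sign and comparing are exact. The machine also has a Turing tape for discrete computations. The \emph{runtime} is the number of real operations plus the number of bit operations.
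\end{definition}

The machine cannot round, take roots or read exponents. A \emph{stored} number is the exact content of a register. We call $M'$ an \emph{$\eta$-perturbation} of $M$ if $|M'-M|\le\eta|M|$, so zero entries stay zero. By the Oettli--Prager theorem \cite{OP}, $x$ solves an $\eta$-perturbation of $Ax=y$ if and only if $|Ax-y|\le\eta(|A||x|+|y|)$.

\begin{problem}[Smale's 9th problem with round-off]\label{prob}
Is there a machine with round-off, with runtime polynomial in $n$ alone, whose answer to \eqref{eq:S} is always exact for some $\pol(n)u$-perturbation of the input?
\end{problem}

Since the input is known only up to a $u$-perturbation, the dependence on $u$ cannot be improved.

\section{Main Theorem I: Smale's 9th with round-off -- Feasibility}

The answer to Problem \ref{prob} is yes.

\begin{theorem}\label{thm:I}
There are a constant $C$ and a deterministic machine with round-off, with runtime at most $n^C$, such that for every $u\le n^{-C}$ and every input to \eqref{eq:F} one of the following happens.
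\begin{itemize}
\item[(i)] The machine outputs $x$ with $x_J\ge0$ and $|Ax-y|\le n^Cu\,(|A||x|+|y|)$.
\item[(ii)] The machine outputs `infeasible', and \eqref{eq:F} has no solution.
\end{itemize}
The same holds for \eqref{eq:S}, with $Ax-y\ge-n^Cu\,(|A||x|+|y|)$ in (i). Here $A$ and $y$ denote the exact data.
\end{theorem}

\begin{remark}[Relative and absolute errors]
An absolute backward error can be obtained by truncating the data and applying \cite{Khachiyan}, at a cost that grows with the number of digits. The componentwise problem is much harder, even for a constant error. Consider integer constraints $z_i\le\max(z_j+a,z_k+b)$ in $d$ unknowns. Replace them by $x_i\le t^ax_j+t^bx_k$ and $x\ge1$, where $t=8^d$. A solution $z\ge0$ gives the solution $t^z$. Conversely, a solution with backward error $1/3$ gives a $z$ that violates each constraint by less than $1/d$, which by integrality implies feasibility. So the problem contains mean-payoff games, a connection known from \cite{AGG,ABGJ}.
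\end{remark}

\section{Main Theorem II: Smale's 9th with round-off -- Computing minimisers}

As stressed in \cite{BHV}, a nearly optimal value says little about a minimiser. The next theorem therefore provides exact optimality.

\begin{theorem}\label{thm:II}
There are a polynomial $\pol$ and a randomised machine with round-off, with runtime at most $\pol(n)$, such that the following holds for every $u\le2^{-\pol(n)}$ and every input to \eqref{eq:LP}. The machine outputs `infeasible', `unbounded' or a vector. With probability at least $1-2^{-n}$ there is a $2^{\pol(n)}u$-perturbation of $(A,y,c)$ for which the verdict is correct, or of which the vector is an exact minimiser.
\end{theorem}

Taking $u=10^{-L}2^{-\pol(n)}$ gives the following.

\begin{corollary}[The extended Smale's 9th problem]\label{cor}
Let $\Omega$ be a class of LPs. Suppose that every $10^{-L}$-perturbation of each $\iota\in\Omega$ has a minimiser, and that all its minimisers lie within $10^{-K}$ of the set of minimisers of $\iota$. Then $K$ correct digits can be computed on $\Omega$, with probability at least $1-2^{-n}$, by $\pol(n)$ operations with $L+\pol(n)$ working digits. The algorithm does not depend on $\Omega$.
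\end{corollary}

\begin{remark}[Limitations]
The polynomials have large degree, and no claim of practicality is made. Theorem \ref{thm:II} is randomised and loses polynomially many digits; we do not know whether either feature is necessary. Lasso and semidefinite programming are not covered.
\end{remark}

\section{Mathematical preliminaries for the proofs}

Rational LPs are solved on the Turing tape in polynomial time \cite{Khachiyan}. We also need two further results. The first is due to OpenAI \cite[Theorem 2]{OpenAI}. We quote it in the form stated and proved in \cite[\S3]{LXF}.

\begin{theorem}[Extremal prices]\label{thm:prices}
Let $d,R'\ge1$ be integers. There is a deterministic algorithm, with bit cost polynomial in $d$ and $\log(R'+1)$, that queries vectors $\pi\in\Q^d$, receives labels $b\in\{\pm1\}^d$, and returns $\pi^{\rm out}\in\Q^d$ with the following property. Let $S\subset\{1,\dots,d\}\times\{\pm1\}$ be non-empty, and let $a_{j,\sigma}\in[-R',R']$ be integers for $(j,\sigma)\in S$. Suppose that, at every query, $b_j=\sigma$ whenever $(j,\sigma)$ maximises $a_{j,\sigma}-\sigma\pi_j$ over $S$ and this maximum is non-negative. Then $\sigma\pi^{\rm out}_j\ge a_{j,\sigma}$ for all $(j,\sigma)\in S$.
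\end{theorem}

\begin{theorem}[{\cite[Proposition 1.39]{LLL}}]\label{thm:LLL}
Given $v\in\Q^k$ and a rational $\epsilon\in(0,1)$, one can find in polynomial time $z\in\Z^k$ and an integer $1\le q\le2^{k(k+1)/4}\epsilon^{-k}$ with $\|qv-z\|\le\epsilon$.
\end{theorem}

Call two subspaces \emph{$\delta$-close} if each vector $v$ of either is within $\delta\|v\|$ of the other.

\begin{lemma}\label{lem:box}
Let $\mathcal Q$ be a box with $[-\gamma,\gamma]^k\subset\mathcal Q\subset[-1,1]^k$, and let $\mathcal L,\mathcal L'$ be $\delta$-close. The maxima of $v_j$ over $\mathcal L\cap\mathcal Q$ and $\mathcal L'\cap\mathcal Q$ differ by at most $2\delta/\gamma$. The same holds for $|v_j|$.
\end{lemma}
\begin{proof}
If $v\in\mathcal Q$ and $\|v'-v\|\le\delta$, then $v'/(1+\delta/\gamma)\in\mathcal Q$.
\end{proof}

\section{Tools for proving stability -- Fixed points with no bound on the range}

Fix an integer $s\ge2$ and $\alpha\in\R^s$. In the applications $\alpha$ lists the stored data. Call $f>0$ \emph{tame} if it is within a factor $2^s$ of $|g(\alpha)/g'(\alpha)|$, where $g,g'$ are integer polynomials that do not vanish at $\alpha$, have degree at most $s$, and have absolute coefficient sum at most $2^s$.

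\begin{lemma}\label{lem:count}
There is $k_0\ge s$, polynomial in $s$, such that any tame $f_1,\dots,f_{k_0}$ satisfy $|\sum_ie_i\log_2f_i|\le k_0(s+1)$ for some non-zero $e\in\{0,\pm1\}^{k_0}$.
\end{lemma}
\begin{proof}
Choose $k=k_0$ with $2^k>(k+ks+2)(ks+1)^s$. For $U\subset\{1,\dots,k\}$ put $g_U=\prod_{i\in U}g_i\prod_{i\notin U}g'_i$. A sum over a family of sets $U$ has at most $(ks+1)^s$ coefficients, each of size at most $2^{k+ks}$. There are $2^{2^k}$ families, so two give the same sum. Hence a non-empty sum $\sum\pm g_U$ vanishes identically. At $\alpha$ its terms are non-zero, and the largest is at most $2^k$ times another in absolute value. The ratio of these two terms gives $e$.
\end{proof}

Let $d\le s$, and let $\tau\le1/100$ be a power of two. We consider maps $F:\R^d_{>0}\to\R^d_{>0}$ with
\begin{equation}\label{eq:nonexp}
\varrho_j(X):=F_j(X)/X_j\in[\tau,1],\qquad t^{-1}X'\le X\le tX'\ \Longrightarrow\ F(X)\le tF(X').
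\end{equation}

\begin{definition}[Evaluator]
A \emph{probe} of $X$ asks for the value of $fX_j^{\pm1}X_k^{\pm1}$, where $f>0$ is stored. An answer is a rational with $O(\log(1/\tau))$ bits. It is \emph{admissible} for $X$ if it is within a factor $1+\tau$ of that value clipped to $[\tau,1/\tau]$. An \emph{evaluator of accuracy $\eta$} is a procedure with round-off that accesses $X$ only by probes and has two properties.
\begin{itemize}
\item[(a)] As long as the answers received are all admissible for some $X$, the next probed $f$ is tame.
\item[(b)] It outputs rationals that equal $\varrho_j(X)$ up to relative error $\eta$, for every $X$ for which all answers are admissible.
\end{itemize}
\end{definition}

If all probes are of the form $fX_j/X_k$, the answers impose constraints $X_j\ge f'X_k$. Regard these as weighted arcs $j\to k$. When the constraints are feasible, the infimum of $X_j/X_k$ is the largest product along a path from $j$ to $k$, or zero if there is none. Taking for $X_j$ the largest product along any path from $j$, the empty one included, gives a solution. The Bellman--Ford recursion computes both without subtraction, hence with relative error $O(du\log(1/\tau))$.

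\begin{proposition}\label{prop:engine}
There is an absolute constant $C_0$ with the following property. Suppose that $\log_2(1/\tau)\le2^s$, that $u\le\tau/(s^{C_0}\log_2(1/\tau))$, and that $F$ satisfies \eqref{eq:nonexp} and has an evaluator of accuracy $s^{-C_0}$. Then $\pol(s,\log(1/\tau))$ operations and evaluator calls yield $h\in\{0,\pm1\}^d$ such that, for some $X$ and all $t\ge1$, the point $X(t)=(t^{h_j}X_j)_j$ satisfies
\begin{equation}\label{eq:ray}
\varrho_j(X(t))>\tfrac18\ \text{ if }h_j=1,\qquad
\varrho_j(X(t))>\tfrac1{16}\ \text{ if }h_j\ge0,\qquad
\varrho_j(X(t))<\tfrac14\ \text{ if }h_j\le0.
\end{equation}
If all probes are of the form $fX_j/X_k$, such an $X$ is obtained as a stored vector.
\end{proposition}

\begin{proof}
We replace logarithms by short substitutes and look for a discounted fixed point of $F$ in the substitute coordinates. Put
\[
D=(2d+1)16^d,\qquad H=100k_0^2D,\qquad Q=2^{k_0^2}(8H)^{k_0},\qquad\Lambda_0=2^{C_1k_0},
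\]
where $C_1$ is a large absolute constant.

{\bf Step I: Comparing logarithms.} Square the computed $1+1$ repeatedly, $q_0$ times, to get $g_0$. Here $q_0$ is least with $2^{q_0}\ge H^3Q\Lambda_0$. In this proof logarithms are to the base $\varpi=g_0^{2^{-q_0}}=2(1+O(u))$, so that $\log g_0=2^{q_0}$ exactly. Put $\Lambda=\log(1/\tau)\le\Lambda_0$. Using $2$ in place of $\varpi$ for exponents of size $O(\Lambda)$ causes an error $O(\Lambda u)$, which is negligible below.

Consider a form $a_0\log g_0+\sum_{i\le k}a_i\log f_i$ with short rational coefficients and stored $f_i$. Clear denominators, compute the corresponding product by repeated squaring, and compare it with $1$. An $e$-th power has logarithmic error $O(|e|u)$. So we obtain the sign of the form unless its absolute value is $O((k+\sum|a_i|)u)$. All constant terms used below are at most $2^{q_0}$ and are represented with $|a_0|\le1$. Forms and their ratios can thus be measured by bisection.

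{\bf Step II: Separating the scales.} We keep a list of tame \emph{seeds} $f_1,\dots,f_k$ with $k<k_0$, initially empty. Start from $v=(\log f_i)_i$. Repeat the following step, continuing if $\|v\|\ge16HQ\Lambda_0$ and stopping if $\|v\|<8HQ\Lambda_0$, with either choice allowed in between.

Pick $i_0$ with $|v_{i_0}|\ge\|v\|/2$, measure $v/|v_{i_0}|$ to within $1/(8HQ)$, and apply Theorem \ref{thm:LLL} with $\epsilon=1/(8H)$. With $\lambda=|v_{i_0}|/q$ we get
\[
\|v-\lambda z\|\le\lambda/(4H),\qquad\lambda\ge4H\Lambda_0,\qquad\lambda\|z\|\le2\|v\|,\qquad\|z\|\le3q.
\]
Replace $v$ by $v-\lambda z$. Coordinate $i_0$ becomes zero and zero coordinates stay zero, so there are $r\le k$ steps. We keep $v$ and $\lambda$ as rational forms in the $\log f_i$. The coefficient sums of $v_i$ and $q\lambda$ are at most $4^k$, so the errors of Step I are negligible compared with $\Lambda_0$.

Number the scales increasingly as $\lambda_1,\dots,\lambda_r$, and let $Z_j$ be the norm of the corresponding $z$. Put $\lambda_0=1$. For the final $v$, let $Z_0$ be an integer between $\max(\|v\|,\Lambda_0)$ and twice this number. Then
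\begin{equation}\label{eq:gap}
\lambda_{j+1}\ge HZ_j\lambda_j\qquad(0\le j<r).
\end{equation}
Define integers of polynomial length by $\hat\lambda_0=1$ and $\hat\lambda_{j+1}=HZ_j\hat\lambda_j$ for $0\le j\le r$.

{\bf Step III: Substitute logarithms.} Given a tame $f$, look for $a(f)\in\Z^r$ with
\[
|a_j(f)|\le k_0Z_j,\qquad\Big|\log f-\sum_{j\ge1}a_j(f)\lambda_j\Big|\le2k_0Z_0,
\]
by rounding from the largest scale downwards. By \eqref{eq:gap} this succeeds whenever such a vector exists with remainder at most $k_0Z_0$. In particular it succeeds if $\log f$ is within $Z_0$ of a $\{0,\pm1\}$-combination of the logarithms of the seeds. On failure, append $f$ to the seeds and restart from Step II. Lemma \ref{lem:count}, applied to the last seed occurring in a relation, shows that the list never reaches length $k_0$.

The remainder cannot be measured accurately, since its coefficients may be large. We therefore also keep \emph{references} $g_1,g_2,\dots$ with linearly independent vectors $a(g_i)$, and we clear them whenever the seeds change. Accept $f$ if $a(f)=\sum t_ia(g_i)$ with all $|t_i|\le2$. If $a(f)$ is outside the span, add $f$ to the references. If some $|t_i|>2$, replace $g_i$ by $f$. In both cases restart Steps IV--VI. A replacement multiplies the Gram determinant of the $a(g_i)$ by more than $4$. This determinant is a positive integer of polynomial length, so there are polynomially many restarts.

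For accepted $f$ put
\[
\varphi(f)=\log f-\sum_it_i\log g_i,\qquad\psi(f)=\sum_{j\ge1}a_j(f)\hat\lambda_j+\varphi(f).
\]
Then $|\varphi(f)|\le6k_0^2Z_0$, and Step I measures $\psi(f)$ to within $O(k_0u)+\tau/100$. For accepted $f^{(i)}$, integers $e_i$ with $\sum|e_i|\le D$, and real $|c|\le DZ_0$, we have
\begin{equation}\label{eq:sign}
\operatorname{sgn}\Big(c+\sum_ie_i\log f^{(i)}\Big)=\operatorname{sgn}\Big(c+\sum_ie_i\psi(f^{(i)})\Big).
\end{equation}
Indeed, the two numbers are equal if $\sum e_ia(f^{(i)})=0$. Otherwise the highest non-zero coordinate of this vector determines both signs, by \eqref{eq:gap} and the choice of $H$.

{\bf Step IV: Evaluation at substitute points.} Write $X=\varpi^\theta$ and $G_j(\theta)=\log(8\varrho_j(X))$. By \eqref{eq:nonexp}, the map $\theta\mapsto\theta+G(\theta)$ is nonexpansive, and each $G_j$ ranges in an interval of length $\Lambda$. A probe concerns $\log f+\ell(\theta)$, where $\ell(\theta)=\pm\theta_j\pm\theta_k$.

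To \emph{evaluate at} $p\in\Q^d$, run the evaluator and answer each probe, to relative accuracy $\tau/4$, as if this quantity were $w=\psi(f)+\ell(p)$. Call $\theta$ a \emph{lift} of the run if, for each probe, $\log f+\ell(\theta)$ equals $w$ when $|w|\le\Lambda$, is at least $\Lambda$ when $w>\Lambda$, and is at most $-\Lambda$ when $w<-\Lambda$. All answers are admissible for a lift.

We use the following transfer principle. Take a system of linear inequalities in at most $2d$ unknowns, with integer rows of $\ell^1$-norm at most $4$. Let the right-hand sides be $c$ or $c\pm\log f$, with $|c|\le\Lambda$ and $f$ accepted. \emph{If the system is feasible with $\psi(f)$ in place of $\log f$, then it is feasible.} To see this, note that an infeasible system has a Farkas certificate on at most $2d+1$ rows. By Cramer's rule the multipliers can be taken to be integers at most $4^{2d}$. By \eqref{eq:sign} the same certificate refutes the substituted system.

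Since $p$ satisfies the substituted conditions, every partial run has a lift. By induction all probed numbers are tame. The evaluator therefore yields a rational vector $\hat G(p)$ within $\eta/2$ of $G(\theta)$ for every $\theta$ for which the answers are admissible, where $\eta=10s^{-C_0}$. Put $\Phi(p)=p+\hat G(p)$. We claim that any two evaluations with no restart between them satisfy
\begin{equation}\label{eq:pair}
\|\Phi(p)-\Phi(p')\|\le\|p-p'\|+\eta.
\end{equation}
Fix $j$ and a sign $\sigma$, and let $g=\|p-p'\|-\sigma(p_j-p'_j)\ge0$. It suffices to find lifts with $\sigma(G_j(\theta)-G_j(\theta'))\le g$. If $g>\Lambda$, any lifts will do. Otherwise add to the conditions on the two lifts the inequalities
\[
\pm(\theta_k-\theta'_k)-\sigma(\theta_j-\theta'_j)\le g\qquad(1\le k\le d).
\]
The pair $(p,p')$ satisfies the substituted system, so such lifts exist. Nonexpansiveness now gives the claim.

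{\bf Step V: A fixed point in the presence of noise.} Let $R=2^P$ be the least power of two with $R\ge(2d+2)\hat\lambda_{r+1}$. Then $P\le\pol(s)$, independently of $C_0$. We seek $p$ with $\hat G(p)\approx p/R$. The reduction from contractions to Theorem \ref{thm:prices} in \cite{LXF,Fearnley} would require $\eta\ll1/R$. We avoid this by repeated regularisation, a device familiar from convex optimisation \cite{AZ}.

Put $\beta_i=2^i/R$, $B_i=\sum_{l\le i}\beta_l$ and $c_0=0$. For $i=0,\dots,P$ let
\[
\Psi_i(p)=\Big(\Phi(p)+\sum_{l\le i}\beta_lc_l\Big)\Big/(1+B_i).
\]
Run the algorithm of Theorem \ref{thm:prices} with $R'=\lceil20R\Lambda_0/\eta\rceil$. Answer a query $\pi$ with the signs of $\Psi_i(p)-p$ at $p=\eta\pi$, and set $c_{i+1}=\eta\pi^{\rm out}$. Finally evaluate at $c_{P+1}$.

For the analysis, let $p^1,p^2,\dots$ be all the points evaluated since the last restart. Define $\bar\Phi_j(p)$ as $\min_k(\Phi_j(p^k)+\|p-p^k\|)$, clipped to $[p_j-\Lambda-4,\,p_j+\Lambda+4]$. This is McShane's extension. It is nonexpansive, and by \eqref{eq:pair} it is within $\eta$ of $\Phi$ at each $p^k$. With $\bar\Phi$ in place of $\Phi$, the map $\Psi_i$ becomes a contraction with factor $\kappa_i\le1-\beta_i/3$. Let $p_i^*$ be its fixed point, and put $e_i=10\eta/\beta_i$. We show by induction that
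\begin{equation}\label{eq:stage}
\|c_{i+1}-p_i^*\|\le e_i\quad(i\le P),\qquad\|p_{i+1}^*-p_i^*\|\le e_i\quad(i<P).
\end{equation}

We have $\|p_0^*\|\le R(\Lambda+4)$, so inductively $\|p_i^*\|\le R(\Lambda+5)$. Take $M=9/\beta_i$ and $a_{j,\sigma}=\lfloor\sigma(p_i^*)_j/\eta\rfloor-M\in[-R',R']$. Suppose that $(j,\sigma)$ attains a non-negative maximum of $a_{j,\sigma}-\sigma\pi_j$. Then $\omega=\sigma(p_i^*-p)_j$ satisfies $\omega\ge M\eta$ and $\|p_i^*-p\|\le\omega+\eta$. Hence
\[
\sigma(\Psi_i(p)-p)_j\ge\omega-\kappa_i(\omega+\eta)-\eta\ge\eta>0.
\]
Theorem \ref{thm:prices} applies and gives $\|c_{i+1}-p_i^*\|\le(M+1)\eta\le e_i$. The next contraction moves $p_i^*$ by at most $\beta_{i+1}e_i/(1+B_{i+1})$, and $1-\kappa_{i+1}=B_{i+1}/(1+B_{i+1})$. This proves \eqref{eq:stage}.

Let $p=c_{P+1}$. Summing \eqref{eq:stage} gives $\beta_l\|p-c_l\|\le3\beta_le_{l-1}=60\eta$ for $1\le l\le P$. The equation $\bar\Phi(p_P^*)-p_P^*=\sum_l\beta_l(p_P^*-c_l)$ then yields $\|\hat G(p)-p/R\|\le(60P+41)\eta$. For large $C_0$ we conclude that
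\begin{equation}\label{eq:final}
\|G(\theta)-p/R\|\le1/8
\end{equation}
for every $\theta$ for which the answers in the run at $p$ are admissible.

{\bf Step VI: The ray.} Cut $[R/4,3R/4]$ into $d+1$ equal intervals. The interior of one of them contains no $|p_j|$. Put $h_j=\operatorname{sgn}p_j$ if $|p_j|$ lies above this open interval, and $h_j=0$ otherwise.

If a probe in the last run has $\ell(h)>0$, then $\ell(p)\ge R/(2d+2)>|\psi(f)|+\Lambda$. Its answer is thus the upper clipping value, and it remains admissible when $\ell(\theta)$ increases. The case $\ell(h)<0$ is symmetric. So if the answers are admissible for $X$, they are admissible for all $X(t)$, and \eqref{eq:final} gives \eqref{eq:ray}.

If all probes are quotients, require each answer to be accurate within a factor $1+\tau/2$. A lift satisfies these constraints. The Bellman--Ford recursion then produces a stored $X$ for which all answers are admissible.
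\end{proof}

\section{Proof of Theorem \ref{thm:I} -- Preliminaries: constructing the evaluator}\label{sec:eval}

Let $A\in\R^{m\times d}$ be stored, with no zero row and with $(m+1)d\le n$. Let $J\subset\{1,\dots,d\}$, let $\varepsilon\in(0,1]$ be stored, and put $\gamma=1/(200n)$. Define
\begin{gather*}
r_i(X)=\varepsilon\max_j|a_{ij}|X_j,\qquad
\mathcal K(X)=\{x:\ |x|\le X,\ x_J\ge-\gamma X_J,\ |Ax|\le r(X)\},\\
F_j(X)=\max\Big(\gamma X_j,\ \max_{x\in\mathcal K(X)}|x_j|\Big).
\end{gather*}
Shrinking coordinatewise bounds in this way is in the spirit of \cite{Chubanov}. Since $\mathcal K$ is monotone and positively homogeneous, \eqref{eq:nonexp} holds for $\tau\le\gamma$.

Let $\alpha$ list the entries of $A$ and $\varepsilon$, padded with zeros, and let $s$ be a large multiple of $n^2$. Put $\eta_0=n^{-C_2}$ with $C_2$ large, take $\tau\in[\eta_0^2/2,\eta_0^2]$, and assume that $\nu:=u/\varepsilon\le\eta_0^3$. The symbol $\lesssim$ hides a factor $n^{O(1)}$ whose exponent does not depend on $C_2$.

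\begin{proposition}\label{prop:eval}
The map $F$ has an evaluator of accuracy $\lesssim\eta_0$ and runtime $\pol(n)$, all of whose probes are quotients.
\end{proposition}

\subsection{Scaled matrices}
Let $\Theta$ be the set of all $X$ for which the answers received so far are admissible. \emph{Every estimate below holds uniformly on $\Theta$.} Since $\Theta$ only shrinks, the estimates persist.

By successive pairwise probes, find for each row an index $j(i)$ such that
\[
X_{d+i}:=\varepsilon|a_{i,j(i)}|X_{j(i)}=(1+O(d\tau))\,r_i(X).
\]
This defines $X_k$ for all $k\le d+m$, and all quotients $X_k/X_l$ can be probed. Let $\mathsf A$ be the identity matrix stacked on top of $A$, with rows $\mathsf A_k$.

We process the rows of $\mathsf A$ in order. The state consists of a set $B$ of $d$ processed indices and a stored matrix $V$ with $d$ rows and with columns indexed by $B$. The \emph{scaled form} of a matrix $M$ with such indices has entries $M_{kl}X_l/X_k$. Let $W$ be the scaled form of the exact product $\mathsf AV$, and let $W_B$ consist of its rows in $B$. Call the state \emph{regular} if the processed rows of $W$ have entries at most $10$ in absolute value and $|W_B-I|\le\eta_0$ entrywise. Initially the first $d$ rows are processed, $B=\{1,\dots,d\}$ and $V=I$.

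We have $\sum_j|a_{ij}|X_j\le2dX_{d+i}/\varepsilon$. Suppose that the first $d$ rows of $W$ are $\lesssim1$. Then all rows are $\lesssim1/\varepsilon$, and the componentwise error bound for matrix products gives two facts.
\begin{itemize}
\item[(R1)] The scaled form of the computed $\mathsf AV$ differs from $W$ by $\lesssim\nu$.
\item[(R2)] Let the stored matrix $M$ have scaled form $M^{\rm sc}$ with entries $\lesssim1$. Replacing $V$ by the computed $VM$ replaces $W$ by $WM^{\rm sc}$, up to an error $\lesssim\nu$.
\end{itemize}

\subsection{Separating information from round-off}
Consider a regular state and an index $k\notin B$, processed or not. Let $\hat w$ be the computed row $\mathsf A_kV$, extended by $\hat w_k=1$. Write $\|\hat w\|_X=\max_l|\hat w_l|X_l$.

\begin{lemma}\label{lem:measure}
Without any probe, one can mark some entries of $\hat w$ as \emph{significant} so that the following holds. Significant entries have tame absolute values. All other entries satisfy $|\hat w_l|X_l\lesssim\eta_0\|\hat w\|_X$ on $\Theta$.
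\end{lemma}
\begin{proof}
Regularity implies that $\mathsf A_B$ is invertible. Let $w=\mathsf A_k\mathsf A_B^{-1}$, extended by $w_k=1$. Its entries are, up to sign, ratios of minors of $A$. The scaled form of $\mathsf A_k\mathsf A_B^{-1}$ is $W_kW_B^{-1}$. By (R1) there is a known $\eta_1\lesssim\eta_0$ with
\begin{equation}\label{eq:uniform}
\|w-\hat w\|_X\le\eta_1\|\hat w\|_X\qquad\text{for all }X\in\Theta.
\end{equation}
Put $c_{il}=\inf_\Theta X_i/X_l$ and $\mu_l=\max_i|\hat w_i|c_{il}$. The Bellman--Ford recursion computes $\mu_l$ with small relative error. We can therefore mark the entries so that significant ones have $|\hat w_l|>4\eta_1\mu_l$, while the others have $|\hat w_l|\le16\eta_1\mu_l$. The claim for the latter follows from $\mu_lX_l\le\|\hat w\|_X$.

The set $\Theta$ is a cone that is closed under coordinatewise minima. Hence $(c_{il})_i$ is a limit of points of $\Theta$ with $X_l=1$. Passing to this limit in \eqref{eq:uniform} gives $|w_l-\hat w_l|\le\eta_1\mu_l$. So a significant entry is within a factor $2$ of the exact ratio of minors $w_l\ne0$.
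\end{proof}

We only probe numbers formed from at most two significant entries and at most two factors $\varepsilon|a_{ij}|$. These are tame, which gives property (a) of an evaluator.

To \emph{measure} a regular state, probe $|\hat w_l|X_l/X_k$ for each processed $k\notin B$ and each significant $l\in B$. Form a rational matrix $\widetilde W$ from the answers and the signs of the $\hat w_l$. Put zero for entries that are not significant and for answers below $2\tau$, and put $\widetilde W_B=I$. Then $|\widetilde W-W|\lesssim\eta_0$ on the processed rows. Moreover, if $\widetilde W_{kl}\ne0$, then $X_l/X_k$ is constant on $\Theta$ up to a factor $1+O(\tau)$.

\subsection{Proof of Proposition \ref{prop:eval}}
We use three subroutines.

{\it Subroutine} {\bf Refine.} Suppose that the processed rows are bounded by a constant and $|W_B-I|\lesssim\eta_0$. Replace $V$ by $V(2I-\mathsf A_BV)$. By (R1) and (R2), the new $W_B$ is $I-(W_B-I)^2$ up to an error $\lesssim\nu$. It is therefore within $\eta_0$ of $I$ when $C_2$ is large. The other processed rows change by $\lesssim\eta_0$.

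{\it Subroutine} {\bf Insert.} Start from a regular state whose processed rows are bounded by $3$, and let $k$ be the next row. By pairwise probes among the significant entries, find $l$ with $|\hat w_l|X_l\ge\|\hat w\|_X/2$. If $l=k$, then row $k$ of $W$ is bounded by $3$ and nothing needs to change.

Otherwise exchange $l$ for $k$ in $B$, using the column operations
\[
V_k\leftarrow V_l/\hat w_l,\qquad V_i\leftarrow V_i-(\hat w_i/\hat w_l)V_l\quad(i\in B\setminus\{l\}).
\]
The scaled multipliers are at most $2$. Their relative errors are $O(u)$, which affects $W$ by $\lesssim u/\varepsilon=\nu$. By (R1) and (R2), row $k$ becomes a unit vector up to an error $\lesssim\nu$. The other rows of $W_B$ remain unit vectors up to an error $\lesssim\eta_0$. All processed rows are bounded by $9$ up to an error $\lesssim\nu$. Refine now gives a regular state.

{\it Subroutine} {\bf Rebalance.} Measure the state. On the Turing tape, find a set $B'$ of $d$ processed rows with $|\widetilde W\widetilde W_{B'}^{-1}|\le2$. To do so, start from $B$ and exchange a row whenever this more than doubles $|\det\widetilde W_{B'}|$. By Hadamard's inequality there are $O(d\log(2d))$ exchanges. Since $\widetilde W$ contains $I$, we also have $|\widetilde W_{B'}^{-1}|\le2$.

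Compute an approximate point $X^\circ$ of $\Theta$ by the Bellman--Ford recursion, and put
\[
M_{il}=(\widetilde W_{B'}^{-1})_{il}\,X_i^\circ/X_l^\circ\qquad(i\in B,\ l\in B').
\]
This entry can be non-zero only if $i$ and $l$ are connected through non-zero entries of $\widetilde W$. In that case $X_i/X_l$ is constant on $\Theta$ up to a factor $1+O(n\tau)$. So $M^{\rm sc}$ differs from $\widetilde W_{B'}^{-1}$ by $\lesssim\tau$ on all of $\Theta$. Replace $(B,V)$ by $(B',VM)$. By (R2), the processed rows of $W$ become $\widetilde W\widetilde W_{B'}^{-1}$ up to an error $\lesssim\eta_0$. Refine gives a regular state bounded by $3$.

Apply Insert and Rebalance to each row in turn, and measure the final state. The same invariant is restored after every row, so errors do not accumulate. The column space of $W$ is $\{((\mathsf Ax)_k/X_k)_k:x\in\R^d\}$. It is $\delta$-close to that of $\widetilde W$ with $\delta\lesssim\eta_0$, and this remains true when $X_{d+i}$ is replaced by $r_i(X)$. By Lemma \ref{lem:box}, rational LPs with matrix $\widetilde W$ give each $\varrho_j(X)\ge\gamma$ with relative error $\lesssim\eta_0$. \qed

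\section{Proof of Theorem \ref{thm:I}}

We keep the notation of \S\ref{sec:eval} and first treat homogeneous systems. Zero rows are discarded throughout.

\begin{proposition}\label{prop:hom}
In runtime $\pol(n)$ one can compute $x$ with $x_J\ge0$ and $|Ax|\le O(d^2\varepsilon)|A||x|$, whose support contains that of every $v$ with
\begin{equation}\label{eq:witness}
v_J\ge0,\qquad|(Av)_i|\le\varepsilon\max_j|a_{ij}||v_j|\quad\text{for all }i.
\end{equation}
\end{proposition}
\begin{proof}
For large $C_2$, Propositions \ref{prop:eval} and \ref{prop:engine} give $h$ and a stored $X$ satisfying \eqref{eq:ray}. Let $S=\{j:h_j=1\}$.

Suppose that $v$ satisfies \eqref{eq:witness} and is not supported in $S$. For large $t$, the maximum of $|v_j|/X_j(t)$ is attained at some $j\notin S$. Scale $v$ so that this maximum is $1$. Then $v\in\mathcal K(X(t))$, so $\varrho_j(X(t))=1$, contrary to \eqref{eq:ray}. It remains to construct $x$ with support $S$. If $S$ is empty, take $x=0$.

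For $j\in S$ there is a point of $\mathcal K(X(t))$ with $|x_j|\ge tX_j/8$. Divide by $t$ and pass to a limit as $t\to\infty$. The limit is supported in $S$. So after deleting the columns outside $S$ we may assume that $\varrho_j(X)\ge1/8$ for all $j$. Run the evaluator for this smaller matrix, answering the probes from the stored $X$.

The final LPs provide vectors $v^{(j)}=\widetilde W\xi^{(j)}$ with
\[
\|v^{(j)}\|\le1,\qquad v^{(j)}_J\ge-\gamma,\qquad|v^{(j)}_j|\ge1/9.
\]
We combine them without cancellation by Bang's argument \cite{Bang}. Let $b_j=(v^{(i)}_j)_{i\le d}$ and $t_0=1/(2d)$. For signs $\sigma_j$ put $\lambda=\frac32\mathbf 1+t_0\sum_j\sigma_jb_j\in[1,2]^d$. Flip $\sigma_j$ whenever $\sigma_j\langle b_j,\lambda\rangle<t_0\|b_j\|_2^2/2$. Each flip increases $\|\lambda\|_2^2\le4d$ by at least $2t_0^2/81$, so there are polynomially many flips.

At the end, $\bar v=\sum_i\lambda_iv^{(i)}$ satisfies $\|\bar v\|\le2d$ and $|\bar v_j|\ge1/(324d)$ for $j\le d$. Also $\bar v_j\ge1/9-2d\gamma>0$ for $j\in J$. Put $\xi=\sum_i\lambda_i\xi^{(i)}$ and compute $x=V(X_l\xi_l)_{l\in B}$. As in (R2), $(\mathsf Ax)_k/X_k$ differs from $\bar v_k$ by $\lesssim\eta_0$. Hence $x_J>0$, $|x_j|\ge X_j/(400d)$, and
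\[
|(Ax)_i|\le3d\,\varepsilon|a_{i,j(i)}|X_{j(i)}\le1200d^2\varepsilon\,(|A||x|)_i.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:I}]
Apply Proposition \ref{prop:hom} to the stored version of $(A,-y)$, with the last variable also sign-constrained and with $\varepsilon$ approximately $2\eta_0^{-3}u$. If the exact system has a solution $x^*$, then $(x^*,1)$ satisfies \eqref{eq:witness}, because $\varepsilon\ge2nu$. So if the last coordinate of the output is zero, the verdict `infeasible' is correct. Otherwise divide by that coordinate. The divisions and the input errors add $O(u)$ to the backward error, and (i) follows.

For \eqref{eq:S}, solve $Ax-w=y$ with $w\ge0$. A backward error $\eta\le1$ gives
\[
Ax-y\ge(1-\eta)w-\eta(|A||x|+|y|)\ge-\eta(|A||x|+|y|).\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:II}}

{\bf Step I: A generic neighbour.} As in controlled perturbation \cite{HS}, we first move away from degeneracy. Let $\mathsf M=\left(\begin{smallmatrix}A&y\\c^T&0\end{smallmatrix}\right)$ be the exact data, and let $\delta=2^{\pol(n)}u/4$. Multiply the $e$-th entry by $1+\delta\xi_e$, where the $\xi_e$ are independent and uniform among the multiples of $2^{-4n}$ in $[0,1)$. Call the stored result $\mathsf M^\circ$.

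Each minor of the exactly perturbed matrix is a multi-affine polynomial $g(\xi)$. Let $|g|$ be its largest absolute coefficient. For real $a,b$ we have $|a+b\xi_e|\ge2^{-4n}\max(|a|,|b|)$, except with probability $5\cdot2^{-4n}$. By induction on the variables, $|g(\xi)|\ge2^{-4n^2}|g|$, except with probability $5n2^{-4n}$. There are at most $2^n$ minors, so with probability at least $1-2^{-n}$ this bound holds for all of them. We assume that it does. In any case the machine stops when its time bound is reached.

On $[-2,2]^n$ the Lipschitz constant of $g$ is at most $n3^n|g|$. Every $n^{O(1)}u$-perturbation of $\mathsf M^\circ$ corresponds to a point within $n^{O(1)}u/\delta$ of $\xi$. Put $\tau=2^{-C_3n}$ with $C_3$ large. If $\pol$ is large enough, we obtain:
\begin{equation}\label{eq:stable}
\parbox{0.85\textwidth}{the perturbations of $\mathsf M^\circ$ produced by Theorem \ref{thm:I} change each non-zero minor by a relative amount at most $\tau$, and they leave the zero minors zero.}
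\end{equation}
Moreover, a minor is zero exactly when its non-zero entries contain no perfect matching. From now on $A,y,c$ denote the blocks of $\mathsf M^\circ$.

{\bf Step II: Computing minors.} Given a non-zero minor, permute its columns so that its diagonal has no zero. Its leading principal submatrices $M_k$ are then non-singular. Solve $M_kx=e_k$ by Theorem \ref{thm:I}. By Cramer's rule and \eqref{eq:stable}, $x_k$ equals $\det M_{k-1}/\det M_k$ up to relative error $O(\tau)$. Thus every minor can be computed with relative error $O(n\tau)$.

Feasibility of $Ax=y$, $x\ge0$ depends only on the signs of minors. So Theorem \ref{thm:I} decides it correctly, by \eqref{eq:stable}. Assume that the system is feasible. Using a maximum matching, set aside redundant rows so that $A$ has full row rank.

{\bf Step III: The optimal support.} Let $d=N+1$, and let $\mathcal L$ be the space of all $(z,w)=((x_0,x),(v_0,v))$ such that, for some $q$,
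\[
Ax=x_0y,\qquad v=x_0c-A^Tq,\qquad v_0=\langle y,q\rangle-\langle c,x\rangle.
\]
On $\mathcal L$ we have $\langle z,w\rangle=0$, and hence $\langle z,w'\rangle+\langle z',w\rangle=0$ for any two elements. By the Goldman--Tucker theorem \cite{GT}, $\mathcal L$ contains $(z^*,w^*)\ge0$ with $z^*+w^*>0$. The LP has a minimiser if and only if $x_0^*>0$, and then $x^*/x_0^*$ is one.

For $X\in\R^d_{>0}$ write $\hat z_j=z_j/X_j$ and $\hat w_j=w_jX_j$. With $\gamma=1/(200d)$ put
\[
\mathcal K(X)=\{(z,w)\in\mathcal L:\ -\gamma\le\hat z,\hat w\le1\},\qquad F_j(X)=\max\Big(\gamma X_j,\max_{\mathcal K(X)}z_j\Big).
\]
If $t^{-1}X'\le X\le tX'$, then $\mathcal K(X)\subset t\mathcal K(X')$, so \eqref{eq:nonexp} holds. Step IV supplies an evaluator, and Proposition \ref{prop:engine} then gives $h$.

We claim that $z_j^*>0$ implies $h_j=1$, and that $w_j^*>0$ implies $h_j=-1$. Suppose not. Then, for large $t$, the largest coordinate of $(\hat z^*,\hat w^*)$ at $X(t)$ is either some $\hat z_j^*$ with $h_j\le0$ or some $\hat w_j^*$ with $h_j\ge0$. Scale it to $1$.

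In the first case $\varrho_j(X(t))=1$. In the second case, the identity $\langle\hat z,\hat w^*\rangle+\langle\hat z^*,\hat w\rangle=0$ gives $\hat z_j\le2d\gamma$ on $\mathcal K(X(t))$, so that $\varrho_j(X(t))\le1/100$. Both conclusions contradict \eqref{eq:ray}. Thus $h$ reveals the support of $z^*$.

{\bf Step IV: The evaluator.} Choose columns $j_1,\dots,j_m$ in turn. Using probes, let $j_i$ maximise, within a factor $2$, the product of $X_j$ and the absolute minor on the rows $1,\dots,i$ and the columns $j_1,\dots,j_{i-1},j$. Let $B$ be the resulting basis, and let $B^c$ be its complement. The corresponding echelon form of $A$, scaled and with unit pivots, has entries at most $2$. By back substitution, $T=A_B^{-1}A_{B^c}$ satisfies $|T_{ij}|X_j/X_i\le2\cdot3^m$.

Put $\bar y=A_B^{-1}y$ and $\bar c=c_{B^c}-T^Tc_B$. The space $\mathcal L$ is given by
\[
x_B=x_0\bar y-Tx_{B^c},\qquad v_{B^c}=x_0\bar c+T^Tv_B,\qquad v_0=-\langle\bar y,v_B\rangle-\langle\bar c,x_{B^c}\rangle.
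\]
All coefficients are, up to sign, ratios of minors of $\mathsf M^\circ$. Let $\omega$ be the absolute value of one of the numbers $1$, $\bar y_iX_0/X_i$, $\bar c_jX_0X_j$, chosen by probes to be within a factor $2$ of the largest. Divide these numbers by $\omega$ to get a vector $(b_0,b)$ of norm between $1$ and $2$. In the scaled coordinates, $\mathcal L$ is parametrised by
\[
(\hat v_B,\hat x_{B^c})=\zeta,\qquad(\hat x_B,\hat v_{B^c})=S\zeta+b\sigma,\qquad\hat x_0=b_0\sigma,\qquad\langle b,\zeta\rangle+b_0\hat v_0=0,
\]
where the non-zero entries of $S$ are $\pm T_{ij}X_j/X_i$.

Each non-zero entry of $S$, $b$ and $b_0$ is a single probe. The probed numbers are tame, with $\alpha$ the entries of $\mathsf M^\circ$ and $s=O(n^2)$. The parameters $(\zeta,\sigma,\hat v_0)$ range over a hyperplane whose normal has norm at least $1$. The parametrisation and its inverse have norm $2^{O(n)}$. So the probes determine a rational subspace that is $2^{O(n)}\tau$-close to the scaled $\mathcal L$. For large $C_3$, Lemma \ref{lem:box} gives the required accuracy.

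{\bf Step V: The minimiser.} If $x_0^*=0$, output `unbounded'. Otherwise let $S^*$ be the support of $x^*$. Apply Theorem \ref{thm:I} to the feasible system $A_{S^*}x_{S^*}=y$, $x_{S^*}\ge0$, now with all the original rows, and extend the output by zero. The resulting $x$ is exactly feasible for a perturbation $(A',y')$ covered by \eqref{eq:stable}.

The LP with data $\mathsf M^\circ$ has an optimal basis with non-negative reduced costs. By complementary slackness these vanish on $S^*$. Reduced costs are ratios of minors, so by \eqref{eq:stable} both properties persist for $(A',c)$. Extend the corresponding dual vector by zero on the redundant rows. It is dual feasible and complementary to $x$. Hence $x$ is an exact minimiser for $(A',y',c)$, which is a $2^{\pol(n)}u$-perturbation of the original input. \qed

\end{document}
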